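# Coarsening of the condensing zero-range process on a ring in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the symmetric zero-range process with rates $g(n)\approx 1+b/n$, $b>2$, on a ring of $L$ sites at a fixed supercritical density. For arbitrary initial configurations we show that, in the time scale $L^3$, the excess mass sits at every positive time on finitely many motionless condensates. Their masses solve a system of stochastic differential equations, and vanish in turn until one condensate is left.

The limit is unique if the initial excess converges to a finite sum of Dirac masses. If the initial profile is flat, every limit point has of order $t^{-1/3}$ condensates at time $t\le1$, as predicted by Godrèche and by Grosskinsky, Schütz and Spohn.

The main new ingredients are an entropy decay estimate that is uniform in the initial law, and a pathwise bound on the number of large piles that are born.

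**Mathematics Subject Classification:** 60K35, 82C22, 82C26, 60J60.

**Key words:** zero-range process, condensation, coarsening, thermodynamic limit, absorbed diffusion, entropy dissipation.

## 1. Introduction

The symmetric zero-range process on the ring $\mathbb T_L=\mathbb Z/L\mathbb Z$ is the Markov process with generator
$$\mathcal LF(\eta)=\sum_{x\in\mathbb T_L}\sum_{y=x\pm1}g(\eta_x)\,[F(\eta-e_x+e_y)-F(\eta)].$$
Here $\eta_x$ is the number of particles at $x$, and $e_x$ is the configuration with a single particle at $x$. We assume that
$$g(0)=0,\qquad g(n)>0\ \ (n\ge1),\qquad g(n)=1+\frac bn+O(n^{-2}),\qquad b>2. \tag{1.1}$$
These rates give the standard model of condensation [9]. There is a finite critical density $\rho_c$, and we work in the supercritical thermodynamic limit, where the number $N$ of particles satisfies
$$L\to\infty,\qquad N/L\to\rho>\rho_c. \tag{1.2}$$
In equilibrium, about $(\rho-\rho_c)L$ particles occupy one site, and the others form a fluid of density $\rho_c$ [2, 11, 13]. The dynamics has three time scales.

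- *Hydrodynamic time $L^2$.* The fluid follows a nonlinear heat equation, which was derived for subcritical profiles in [19]. Supercritical profiles are expected not to move.
- *Coarsening time $L^3$.* The excess particles gather into piles, and large piles grow at the expense of small ones. Heuristic arguments and simulations [10, 11] predict that piles grow like the cube root of time.
- *Metastable time $L^{1+b}$.* The last condensate jumps from place to place. Under (1.2) this was proved in [1] for $b>20$.

We are concerned with the second scale. The closest earlier result is due to J. Beltrán, M. Jara and C. Landim [4], and was corrected and extended in [3]. For a *fixed* number of sites and $N\to\infty$, they proved that the mass fractions converge to a diffusion that is absorbed at the faces of the simplex. They posed as an open problem the case where the number of sites grows with the number of particles [4, Section 1]. A result in the thermodynamic limit is known for the inclusion process started from finitely many condensates [14]. That model has no fluid.

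The fluid is the source of the difficulty. Condensates exchange mass through it, driven by rate differences of order $1/L$. Under (1.1) the process is not attractive, and the fluid has heavy tails, with infinite variance for $b\le3$. It could therefore produce new condensates. Moreover, a general initial configuration has no condensates at all and is far from local equilibrium.

We obtain the limit dynamics for every $b>2$ and all initial data (Theorem 3.1), together with matching upper and lower bounds on the number of condensates (Theorem 3.2).

The first tool is an entropy decay estimate (Proposition 4.1). We compare the process with independent birth and death chains, an idea used in [1] near a single condensate. In our case the reservoir is chosen at random among the large piles, and the dissipation itself shows that such piles exist. After a time $o(L^3)$ the entropy is a small power of $L$, and from then on the fluid stays regular.

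This much entropy still allows new piles to appear. The second tool (Proposition 4.3) shows that they appear rarely. A pile can grow quickly only if another pile is close to it, and close pairs dissipate entropy. Between two births we follow the masses through harmonic test functions, as in [4]. We pass through the extinctions by restarting from well prepared data and arguing by induction on the number of condensates. This is the scheme used by M. Colombo and M. Gobbino [5] for collisions of plateaus in the semidiscrete Perona-Malik equation.

One question remains open. For a flat initial profile we describe all limit points, but we do not prove that they coincide. In particular we obtain the coarsening exponent, but not the self-similar distribution expected in [4].

Section 2 fixes the notation and introduces the limit problem. Sections 3 and 4 contain the statements of the results and of the tools. All proofs are in Section 5.

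## 2. Notation and definitions

### 2.1 Configurations and measures

We always assume (1.1) and (1.2), and that $L$ is large. We set $m:=\rho-\rho_c$ and fix an exponent
$$1<p<\min\{2,(b+1)/3\}.$$
In particular $p<b-1$. Positive constants $c,C$ depend only on $g,\rho,p$, unless stated otherwise. The distance on the ring is written $|x-y|$, and the whole ring counts as an arc.

Let $\nu$ be the probability on $\mathbb N=\{0,1,\dots\}$ with $g(n)\nu(n)=\nu(n-1)$ for $n\ge1$. Then
$$\nu(n)\asymp(n+1)^{-b},\qquad \nu(g)=1,\qquad \rho_c:=\sum_n n\,\nu(n)<\infty.$$
Let $\Omega_N$ be the set of configurations with $N$ particles. The process is reversible with respect to
$$\pi(\eta):=\mathcal Z^{-1}\prod_x\nu(\eta_x),\qquad \mathcal Z:=\nu^{\otimes L}(\Omega_N).$$
We define $\pi(\xi)$ for $\xi\in\Omega_{N-1}$ by the same formula, with the same $\mathcal Z$. Thus
$$\pi(\eta-e_x)=g(\eta_x)\,\pi(\eta). \tag{2.1}$$
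By the law of large numbers, $L-1$ given sites hold at most $N$ particles with $\nu^{\otimes L}$-probability at least $1/2$. Hence $cL^{-b}\le\mathcal Z\le1$.

From now on **$\eta(t)$ denotes the process with generator $L^3\mathcal L$**. We observe it through
$$\sigma^L(t):=\frac1L\sum_x(\eta_x(t)-\rho_c)\,\delta_{x/L},$$
and through the decreasing rearrangement $\lambda^L(t)$ of the numbers $\eta_x(t)/L$, completed with zeros. We use the weak topology for measures on $\mathbb T=\mathbb R/\mathbb Z$, and the sup norm for sequences.

### 2.2 Entropy and dissipation

Let $\mu=u^2\pi$ be a probability on $\Omega_N$, with $u\ge0$. Its entropy is $H:=E_\mu\log u^2$. For an arc $B$ and $\xi\in\Omega_{N-1}$ we set
$$\Gamma_B(\xi):=\sum_{x,x+1\in B}[u(\xi+e_{x+1})-u(\xi+e_x)]^2,\qquad \mathcal D_B:=L^3\sum_\xi\pi(\xi)\Gamma_B(\xi).$$
We drop $B$ when it is the whole ring. We write $H(t)$ and $\mathcal D(t)$ when $\mu$ is the law of $\eta(t)$. Since $\min\pi\ge e^{-CL}$, we always have $H\le CL$.

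We use the following known facts, where $\mathrm{Ent}(F):=E[F\log F]-E[F]\log E[F]$.

**Theorem A (Classical inequalities).**

1. *([15, Appendix 1]) We have $H'(t)\le-\mathcal D(t)$. Every event $E$ in path space satisfies $P(E)\le(H(0)+\log2)/\log(1/P_\pi(E))$.*
2. *([6]) On a product space, $\mathrm{Ent}(F)$ is at most the sum of the averaged one-variable entropies. On a finite probability space whose smallest atom is $a\le1/4$, we have $\mathrm{Ent}(v^2)\le2\log(1/a)\,\mathrm{Var}(v)$.*
3. *(Hardy, [12, Theorem 346]) For $v:\mathbb N\to\mathbb R$ and every integer $\Lambda\ge1$,*
$$\sum_{n\le\Lambda}\nu(n)[v(n)-v(0)]^2\le C\sum_{n<\Lambda}\nu(n)(n+1)^2[v(n+1)-v(n)]^2.$$
4. *(Bernstein, [7]) If a martingale starts from $0$, has jumps bounded by $1$, and has predictable variation at most $V$, then its terminal value exceeds $a$ in modulus with probability at most $2\exp(-a^2/(2V+2a))$.*

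### 2.3 The limit problem

Let $\mathcal A$ be the set of measures $\sigma=\sum_{i=1}^km_i\delta_{x_i}$ on $\mathbb T$, with $k$ finite, $m_i>0$ and $\sum m_i=m$. The points $x_i$ are distinct and cyclically ordered, and indices are taken modulo $k$. Let $\ell_i$ be the length of the arc from $x_i$ to $x_{i+1}$. Let $\lambda(\sigma)$ be the decreasing sequence of the masses, completed with zeros.

The *condensate diffusion* started from $\sigma\in\mathcal A$ is defined as follows. If $k=1$, it is constant. If $k\ge2$, the positions are fixed and
$$dm_i=dJ_{i-1}-dJ_i,\qquad dJ_i=\frac b{\ell_i}\Big(\frac1{m_i}-\frac1{m_{i+1}}\Big)dt+\sqrt{\frac2{\ell_i}}\,dB_i, \tag{2.2}$$
with independent Brownian motions $B_i$. When some masses vanish, we delete their atoms, recompute the lengths, and start again.

This is the absorbed diffusion of [4] for a cycle with conductances $1/\ell_i$. Without drift, the cumulative masses move like the coalescing heavy particles of [17]. Without noise, they solve a periodic version of the plateau system in [5].

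We associate with $\sigma\in\mathcal A$ the quantities
$$\Psi:=\sum_i m_i^{1/2},\qquad \mathcal Q:=\sum_i\frac{m_i^{-3/2}+m_{i+1}^{-3/2}}{\ell_i},\qquad \mathcal P:=\sum_i\frac1{\ell_i}, \tag{2.3}$$
except that $\mathcal Q=\mathcal P=0$ when $k=1$.

**Proposition 2.1.** *The life span of (2.2) is almost surely finite, and the masses extend continuously to its end. Hence the condensate diffusion is well defined. For every starting point in $\mathcal A$,*
$$E\int_0^\infty\mathcal Q\,dt\le C\Psi(0),\qquad E\Psi(t)\le C(1+t^{-1/6}),\qquad E\int_0^\infty\mathcal P\,dt\le C.$$

**Definition 2.2.** A *coarsening process* is an $\mathcal A$-valued process $(\sigma(t))_{t>0}$ such that, for every $s>0$, the process $(\sigma(s+t))_{t\ge0}$ is a condensate diffusion started from $\sigma(s)$.

We say that the zero-range process *converges to $\sigma$* on a time interval if $(\sigma^L,\lambda^L)$ converges in law to $(\sigma,\lambda(\sigma))$, uniformly on compact subintervals. The second component expresses that each atom is carried by a single site.

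## 3. Main results

**Theorem 3.1 (Scaling limit).** *For each $L$, let $\eta(0)$ have an arbitrary law on $\Omega_N$.*

1. *(Limit dynamics) Every subsequence has a further subsequence along which the zero-range process converges on $(0,\infty)$ to a coarsening process.*
2. *(Initial condition) Assume that $\sigma^L(0)$ converges in probability to a deterministic nonnegative measure $\sigma_0$. Then every such limit satisfies $\sigma(t)\to\sigma_0$ in probability as $t\to0^+$.*
3. *(Uniqueness) If moreover $\sigma_0\in\mathcal A$, then the whole sequence converges on $(0,\infty)$ to the condensate diffusion started from $\sigma_0$.*

No local equilibrium is assumed. In statement (3), an atom of $\sigma_0$ may initially be spread over $o(L)$ sites in any way.

**Theorem 3.2 (Coarsening law).** *Let $k(t)$ be the number of atoms of a coarsening process.*

1. *We have $Ek(t)\le Ct^{-1/3}$ for $t\le1$, and $P(k(t)\ge2)\le Ce^{-ct}$ for all $t>0$.*
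2. *If $\sigma(t)\to m\,dx$ in probability as $t\to0^+$, then for $t\le1$*
$$E[1/k(t)]\le Ct^{1/3},\qquad\text{and hence}\qquad ct^{-1/3}\le Ek(t)\le Ct^{-1/3}.$$

By Theorem 3.1, statement (2) applies to all limit points when the initial density is macroscopically flat. In that case a single condensate is unlikely at microscopic time $tL^3$ for small $t$. For large $t$ it is likely, whatever the initial configuration.

## 4. Fundamental tools

The first tool gives the decay of entropy from any initial law. Since $p>1$, the bound makes $\mathcal D^{1/2}$ have a small time integral just after the hydrodynamic scale.

**Proposition 4.1 (Entropy decay).** *For every initial law and every $t\in(0,1]$,*
$$H(t)\le C(\log L)^5\big[t^{-1/2}+L(Lt)^{-p}\big].$$

Next we describe the typical paths. We set
$$\varepsilon:=\frac{1-1/p}{100},\qquad K:=L^\varepsilon,\qquad M:=\lceil L^{1/p}\rceil,\qquad \zeta(n):=\min\Big\{1,\frac{n+1}M\Big\}^2.$$
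Then $K^2\le M\le2LK^{-100}$. A *pile* is a site with at least $M$ particles. A configuration is *regular* if, for every arc $I$,
$$\sum_x\zeta(\eta_x)\le K, \tag{R1}$$
$$\Big|\sum_{x\in I}\big(\eta_x\mathbf 1_{\{\eta_x<M\}}-\rho_c\big)\Big|\le KM, \tag{R2}$$
$$\Big|\sum_{x\in I}(g(\eta_x)-1)\Big|\le K|I|^{1/2}. \tag{R3}$$
In particular it has at most $K$ piles. We also set
$$W(\eta):=\max\Big\{\frac{L^3}{|x-y|\,\eta_y^2}:\ x\ne y,\ \eta_x\ge\eta_y\ge M\Big\},\qquad\max\emptyset:=0.$$

A path is *regular* on a time interval if all its configurations are regular and two more conditions hold there. First, for all $s<t$ and every tent $h(x)=(1-|x-y|/r)_+$ with integer radius $1\le r\le L/2$,
$$\Big|\sum_xh(x)[\eta_x(t)-\eta_x(s)]\Big|\le K\Big(\frac{L^3(t-s)}r\Big)^{1/2}+M. \tag{R4}$$
Second,
$$\int W(\eta(t))\,dt\le K^3. \tag{R5}$$

A sequence of initial laws is *well prepared* if, for every $T$, the path is regular on $[0,T]$ with probability tending to one. Regularity passes to subintervals. Therefore the laws at any tight sequence of stopping times are again well prepared.

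**Proposition 4.2 (Well preparation).** *Let $t_L:=1/K$. For arbitrary initial laws, the laws of $\eta(t_L)$ are well prepared. Under the assumption of Theorem 3.1(2), we also have $\sigma^L(t_L)\to\sigma_0$ in probability.*

Set $n_0:=\lceil4/\varepsilon\rceil+2$ and $\Theta:=n_0\lceil K^2M\rceil$. A *birth* is an upcrossing from $\Theta$ to $2\Theta$ by some occupation number.

**Proposition 4.3 (Few births).** *A path that is regular on an interval of length at most $L$ has at most $4K^8$ births in that interval.*

Well prepared data may have a diverging number of piles. The next result shows that this number becomes finite at once.

**Proposition 4.4 (Coming down from infinity).** *Let the initial laws be well prepared, and let $t\in(0,1]$.*

1. *There are times $s_L\in[t,2t]$ such that $(\sigma^L,\lambda^L)(s_L)$ is tight, and all its limit points have the form $(\sigma,\lambda(\sigma))$ with a random $\sigma\in\mathcal A$.*
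2. *For every smooth $F$ on $\mathbb T$,*
$$\limsup_{L\to\infty}E\,|\langle F,\sigma^L(t)-\sigma^L(0)\rangle|\le C_F\,t^{2/9}.$$

**Proposition 4.5 (Convergence through extinctions).** *Let the initial laws be well prepared. Assume that $(\sigma^L,\lambda^L)(0)$ converges in law to $(\sigma_0,\lambda(\sigma_0))$, with a possibly random $\sigma_0\in\mathcal A$. Then the zero-range process converges on $[0,\infty)$ to the condensate diffusion started from $\sigma_0$.*

## 5. Proofs

### 5.1 Basic estimates

In this subsection $\mu=u^2\pi$ is any probability on $\Omega_N$. A *field* on an arc $B$ is a family $a=(a_x)_{x\in B}$ of real functions on $\Omega_{N-1}$. We set
$$\operatorname{div}a(\eta):=\sum_{x\in B}g(\eta_x)\,a_x(\eta-e_x).$$
Here and below, a term containing the factor $g(0)$ is zero.

**Lemma 5.1 (Divergence estimate).** *Assume that $\sum_xa_x\equiv0$. Let $\Phi$ be a function on $\Omega_N$ such that $\operatorname{div}|a|\le\Phi$, and $\sum_y|a_y|(\eta-e_x)\le\Phi(\eta)$ for every occupied $x\in B$. Then*
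$$|E_\mu\operatorname{div}a|\le2L^{-3/2}\big(|B|\,\mathcal D_B\,E_\mu\Phi^2\big)^{1/2}.$$

*Proof.* Write $u_x:=u(\xi+e_x)$ and $u_*:=\min_Bu_x$. By (2.1),
$$E_\mu\operatorname{div}a=\sum_\xi\pi(\xi)\sum_xa_x(\xi)(u_x^2-u_*^2).$$
We have $0\le u_x^2-u_*^2\le2u_x(|B|\Gamma_B)^{1/2}$. Again by (2.1),
$$\sum_\xi\pi(\xi)\Big(\sum_x|a_x|u_x\Big)^2\le\sum_\xi\pi(\xi)\sum_y|a_y|\sum_x|a_x|u_x^2\le E_\mu\Phi^2.$$
The Cauchy-Schwarz inequality concludes the proof. ∎

Divide the ring into $n\le L$ arcs with sizes between $L/(2n)$ and $2L/n$. Suppose that each arc $B$ carries a field $a^B$ as in the lemma, and that $\sum_B\Phi_B\le CL$. Summing over the arcs gives
$$\sum_B|E_\mu\operatorname{div}a^B|\le C(\mathcal D/n)^{1/2}. \tag{5.1}$$

We build our fields from Stein's equation for $\nu$. If $\vartheta$ is nondecreasing with at most linear growth, then
$$\alpha_\vartheta(n):=\frac1{\nu(n)}\sum_{j>n}\nu(j)[\vartheta(j)-\nu(\vartheta)]$$
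is nonnegative and satisfies
$$g(n)\alpha_\vartheta(n-1)-\alpha_\vartheta(n)=\vartheta(n)-\nu(\vartheta)\qquad(n\ge0). \tag{5.2}$$
Let $\alpha$ correspond to $\vartheta(n)=n$, and let $\beta:=1/\nu$. On an arc $B$ we define
$$A(\xi):=\sum_{y\in B}\alpha(\xi_y),\qquad v_x^+(\xi):=\frac{\alpha(\xi_x)}{A(\xi)},\qquad v_x^-(\xi):=\frac{\beta(\xi_x)}{\sum_{y\in B}\beta(\xi_y)},$$
and $r(\eta):=\big(\sum_{y\in B}(\eta_y+1)^b\big)^{1/b}$.

**Lemma 5.2 (Two weights).** *We have $A(\eta)/A(\eta-e_x)=1+O(1/r)$ and $0\le\operatorname{div}v^\pm\le C$. Moreover*
$$\operatorname{div}v^+\ge\Big(1-\frac Cr\Big)\Big(1+\frac1A\sum_{x\in B}(\eta_x-\rho_c)\Big),\qquad \operatorname{div}v^-\le1+\frac Cr.$$

*Proof.* We have $\alpha(n)\asymp(n+1)^2$, and (5.2) gives $|\alpha(n)-\alpha(n-1)|\le Cn$. Since $A(\eta-e_x)\asymp A(\eta)\ge cr^2$ and $\eta_x\le r$, the estimate on the ratio follows. The bounds on $\operatorname{div}v^+$ then follow by summing (5.2) over $B$.

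For $n\ge1$ we have $g(n)\beta(n-1)=\beta(n)$, hence $|\beta(n)-\beta(n-1)|\le Cn^{b-1}$. The denominator of $v^-$ is comparable to $r^b$, so removing a particle changes it by a factor $1+O(1/r)$. This gives the bound on $\operatorname{div}v^-$. ∎

The next lemma says that, when the dissipation is small, large occupation numbers exist and are few.

**Lemma 5.3 (Large occupation numbers).** *For every integer $\Lambda\ge1$,*
$$E_\mu\frac{\sum_x\eta_x^2}{\sum_x\eta_x^4}\le C\,\frac{1+\mathcal D}{L^2}, \tag{5.3}$$
$$E_\mu\#\{x:\eta_x\ge\Lambda\}\le C\big(1+\mathcal D^{1/3}+L\Lambda^{-p}\big). \tag{5.4}$$

*Proof of (5.3).* Take $B=\mathbb T_L$ and $a:=(L/A)(v^+-v^-)$. Let $s:=A(\eta)/L$, so that $c\le s\le CL$. Hölder's inequality gives
$$\Big(\sum_x(\eta_x+1)^2\Big)^{b-1}\le(N+L)^{b-2}r^b,$$
and hence $1/r\le Cs^{-1}(s/L)^{1/b}$. Since $N-\rho_cL\ge cL$, Lemma 5.2 yields
$$\operatorname{div}a\ge\frac1s\Big(\frac cs-\frac Cr\Big)\ge\frac{c-C(s/L)^{1/b}}{s^2}\ge\frac{c'}{s^2}-\frac{C'}{L^2}.$$
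Lemma 5.1 with $\Phi=C/s$ gives
$$E_\mu s^{-2}\le CL^{-2}+CL^{-1}(\mathcal D\,E_\mu s^{-2})^{1/2}.$$
Thus $E_\mu s^{-2}\le CL^{-2}(1+\mathcal D)$. Finally, $(\sum\eta_x^2)^3\le N^2\sum\eta_x^4$ and $\sum\eta_x^2\ge cA$. So the ratio in (5.3) is at most $Cs^{-2}$.

*Proof of (5.4).* Let $\vartheta(n):=\min\{1,n/\Lambda\}^p$. Since $p<b-1$ and $\vartheta(n)/n^p$ is nonincreasing,
$$\nu(\vartheta)\le C\Lambda^{-p},\qquad\alpha_\vartheta(n)\le C(n+1)\vartheta(n+1).$$
By (5.2), the increments of $\alpha_\vartheta$ are bounded by $C$. On an arc $B$ we set
$$G:=\sum_B\vartheta(\eta_x),\qquad A_\vartheta:=\sum_B\alpha_\vartheta(\eta_x),\qquad a_x(\xi):=\alpha_\vartheta(\xi_x)-A_\vartheta(\xi)v_x^-(\xi).$$
From (5.2) and Lemma 5.2,
$$\operatorname{div}a\ge A_\vartheta+G-C|B|\Lambda^{-p}-(A_\vartheta+C)(1+C/r).$$
Hölder's inequality and $\vartheta(n+1)\le4\vartheta(n)+\Lambda^{-p}$ give $A_\vartheta/r\le C(G+|B|\Lambda^{-p})^{1-1/b}$. By Young's inequality,
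$$\operatorname{div}a\ge G/2-C-C|B|\Lambda^{-p}.$$
We apply (5.1) with $\Phi_B=C\sum_B(\eta_x+1)$, and obtain
$$E_\mu\sum_x\vartheta(\eta_x)\le C\big(n+L\Lambda^{-p}+(\mathcal D/n)^{1/2}\big).$$
We choose $n=1+\lfloor\mathcal D^{1/3}\rfloor$. If this exceeds $L$, then (5.4) is trivial. ∎

### 5.2 Estimates for the limit problem

Let $k\ge2$, $\sum m_i\le C$ and $\sum\ell_i\le2$. By the inequalities of Hölder and Jensen, the quantities in (2.3) satisfy
$$\mathcal Q\ge\frac12\Big(\sum_im_i^{-3/4}\Big)^2\ge ck^{7/2}\ge c'\Psi^7,\qquad\sum_i\frac1{m_i}\le\mathcal Q^{2/3}\Big(\sum_i\ell_i^2\Big)^{1/3}. \tag{5.5}$$
In particular $\mathcal Q\ge c\Psi^7-C$, and this also holds when $k=1$.

**Lemma 5.4.** *Let $\Psi,\mathcal Q$ be nonnegative processes such that $E\Psi(0)<\infty$, $\mathcal Q\ge c\Psi^7-C$, and*
$$E\Psi(t)+c\,E\int_s^t\mathcal Q\le E\Psi(s)+1\qquad(0\le s\le t). \tag{5.6}$$
*Then $E\Psi(t)+E\int_t^\infty\mathcal Q\le C(1+t^{-1/6})$. Moreover, for $t\le1$,*
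$$E\int_0^t\mathcal Q^{2/3}\le\sum_{s=t/2,\,t/4,\dots}s^{1/3}\Big(E\int_s^{2s}\mathcal Q\Big)^{2/3}\le Ct^{2/9}. \tag{5.7}$$

*Proof.* Fix $t$, and suppose that $a:=E\Psi(t)-1$ exceeds a large constant. Let $G(s):=a+cE\int_s^t\mathcal Q$. Then $a\le G(s)\le E\Psi(s)$, so $-G'\ge c'G^7$ by Jensen's inequality. Integrating over $[0,t]$ gives $a^{-6}\ge6c't$. The remaining claims follow from (5.6) and Hölder's inequality. ∎

**Proof of Proposition 2.1.** By Itô's formula, the drift of $\Psi$ under (2.2) is
$$-\frac b2\sum_i\frac{(m_i^{-1}-m_{i+1}^{-1})(m_i^{-1/2}-m_{i+1}^{-1/2})}{\ell_i}-\frac{\mathcal Q}4\le-\frac{\mathcal Q}4.$$
By localization, the integral of $\mathcal Q$ over the life span has expectation at most $4\Psi(0)$. Since $\mathcal Q\ge c$, the life span is finite. The drifts in (2.2) are bounded by $C\mathcal Q$, so the masses have limits at its end. By maximality, at least one limit is zero.

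The function $\Psi$ is continuous at extinctions. Hence the estimates for successive stages add up. They give the first bound and (5.6), and Lemma 5.4 gives the second bound. The third holds because $\sum m_i^2$ is at most $m^2$ and has drift at least $4\mathcal P$. ∎

### 5.3 Entropy decay

We prove Proposition 4.1. The main step is the static inequality
$$H\le C\log L\,\big[1+\mathcal D^{1/3}+L\Lambda^{-p}+\Lambda\mathcal D/L\big], \tag{5.8}$$
valid for every $\mu=u^2\pi$ and every integer $1\le\Lambda\le L$.

*A random reservoir.* Let $\chi_z(\eta):=\eta_z^4/\sum_x\eta_x^4$. For each site $z$, identify $\eta\in\Omega_N$ with its restriction to $\mathbb T_L\setminus\{z\}$. Let $\nu_z$ be the product of the measures $\nu$ over these sites. On this product space define
$$F_z:=u^2\kappa_z^2,\qquad\kappa_z^2:=\chi_z\,\nu(\eta_z)/\mathcal Z,$$
with $F_z:=0$ where there are more than $N$ particles outside $z$. Then $F_z\nu_z=\chi_z\mu$.

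We have $\sum_z\chi_z=1$ and $\sum_z\chi_z\log\chi_z\ge-\log L$. Also $\nu(\eta_z)/\mathcal Z\ge cL^{-b}$ and $\int F_z\,d\nu_z\le1$. Therefore
$$H\le\sum_z\mathrm{Ent}_{\nu_z}(F_z)+C\log L.$$

*Tensorization.* Let $v:\mathbb N\to[0,\infty)$ vanish above $N$. Merging the states above $N$, Theorem A(2) gives
$$\mathrm{Ent}_\nu(v^2)\le C\log L\sum_n\nu(n)[v(n)-v(0)]^2.$$
We estimate the terms with $n\le\Lambda$ by Theorem A(3). The others add up to at most $2\nu(v^2\mathbf 1_{\{n>\Lambda\}})+C\Lambda^{-p}\nu(v^2)$. Applying this to each variable of each $\sqrt{F_z}$, we obtain
$$H\le C\log L\,\big[1+G+E_\mu\#\{x:\eta_x>\Lambda\}+L\Lambda^{-p}\big], \tag{5.9}$$
where, with $\eta':=\eta-e_z+e_x$,
$$G:=\sum_z\sum_{x\ne z}\ \sum_{\eta\in\Omega_N:\ \eta_z\ge1,\ \eta_x<\Lambda}\nu_z(\eta)(\eta_x+1)^2\Big[\sqrt{F_z(\eta')}-\sqrt{F_z(\eta)}\Big]^2.$$
There is no boundary term, because $F_z$ vanishes when $\eta_z=0$.

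*Estimate of $G$.* From $\eta$ to $\eta'$, each of the factors $\eta_z^2$, $\nu(\eta_z)^{1/2}$ and $(\sum_y\eta_y^4)^{-1/2}$ is multiplied by $1+O(1/\eta_z)$. So the same is true of $\kappa_z$. Since $\nu_z\kappa_z^2=\chi_z\pi$,
$$\nu_z(\eta)\Big[\sqrt{F_z(\eta')}-\sqrt{F_z(\eta)}\Big]^2\le C\chi_z(\eta)\pi(\eta)\big[L\,\Gamma(\eta-e_z)+u(\eta)^2\eta_z^{-2}\big].$$
We also have
$$\sum_{x:\,\eta_x<\Lambda}(\eta_x+1)^2\le C\Lambda L,\qquad\sum_z\chi_z(\xi+e_z)\le\frac{\sum_z(\xi_z+1)^4}{\sum_z\xi_z^4}\le C.$$
Using (2.1) and (5.3), we find
$$G\le C\Lambda L\Big[\frac{\mathcal D}{L^2}+E_\mu\frac{\sum\eta_z^2}{\sum\eta_z^4}\Big]\le\frac{C\Lambda}L(1+\mathcal D).$$
Together with (5.9) and (5.4), this proves (5.8).

*Integration in time.* Let $\theta\in(0,1]$. We use (5.8) with $\Lambda=\lfloor cL\theta/\log L\rfloor$ for a small $c$, and apply Young's inequality to the term $\mathcal D^{1/3}$. This gives
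$$H\le\theta\mathcal D+R_\theta,\qquad R_\theta:=C(\log L)^3\big[\theta^{-1/2}+L(L\theta)^{-p}\big].$$
If this choice gives $\Lambda=0$, the same inequality follows from $H\le CL$. Since $H'\le-\mathcal D$, we get $H(t)\le R_\theta+CLe^{-t/\theta}$. We conclude by choosing $\theta=t/\log L$. ∎

### 5.4 Well preparation

We prove Proposition 4.2. Fix $T>0$. Since $p(1-\varepsilon)>1$, Proposition 4.1 gives
$$\int_{t_L}^\infty\mathcal D(t)\,dt\le H(t_L)\le CK^{1/2}(\log L)^5. \tag{5.10}$$

*Conditions (R1) to (R3) in equilibrium.* We have $\nu(\zeta)\le CM^{-p}\le C/L$. Hence $\exp\sum_x\zeta(\eta_x)$ has bounded mean under $\nu^{\otimes L}$.

The variable $y(n):=n\mathbf 1_{\{n<M\}}/M$ lies in $[0,1]$, and satisfies $\nu(y^2)\le C/L$ and $|\nu(y)-\rho_c/M|\le C/L$. Hence $\exp\big(\pm\sum_I(y(\eta_x)-\rho_c/M)\big)$ also has bounded mean.

We use these bounds for (R1) and (R2), and Hoeffding's inequality for (R3). Summing over arcs and dividing by $\mathcal Z$, we see that irregular configurations have $\pi$-measure at most $L^Ce^{-K}$. The total jump rate is at most $CL^4$. So the stationary process visits them before time $T$ with probability at most $(1+T)L^Ce^{-K}$.

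*Condition (R4) in equilibrium.* By reversibility, the increment in (R4) is half the difference of a forward and a backward martingale increment (the Lyons-Zheng decomposition [18]). Both martingales have jumps bounded by $1$, and predictable variation at most $CL^3(t-s)/r$. By Theorem A(4), for given $s,t,h$, inequality (R4) with $M/2$ in place of $M$ fails with probability at most $4e^{-cK^2}$.

We take a union bound over tents and over times in a grid of mesh $L^{-4}$. A cell of the grid contains more than $M/4$ jumps with probability at most $Ce^{-M/4}$. Rounding $s$ up and $t$ down to the grid gives (R4) for all times.

Altogether, (R1) to (R4) hold on $[0,T]$ outside an event of $P_\pi$-probability $e^{-K/2}$. By Theorem A(1) and (5.10), they hold on $[t_L,t_L+T]$ with probability tending to one, for any initial law.

*Condition (R5).* We claim that, for every $\mu=u^2\pi$,
$$E_\mu[W;\ \text{(R1) holds}]\le CK^2(1+\mathcal D)\log L. \tag{5.11}$$
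By (5.10) and Markov's inequality, this implies (R5) with probability tending to one.

Fix $x\ne y$ and $n=2^jM\le N$. Let $E_{x,y,n}$ be the set where (R1) holds, $n\le\eta_y<2n$, and $\eta_x\ge\eta_y$. For $\eta$ in this set, let $\eta^i$ be obtained by moving all but $i$ particles from $y$ to $x$. For $i<\eta_y$ put $\xi^i:=\eta^i-e_x=\eta^{i+1}-e_y$. Then
$$u(\eta)^2\le2u(\eta^0)^2+4n|x-y|\sum_{i<\eta_y}\Gamma(\xi^i).$$
The occupation of $x$ changes at most by a factor $2$. Therefore
$$\pi(\eta)\le Cn^{-b}\pi(\eta^0),\qquad\pi(\eta)\le C\Big(\frac{i+1}n\Big)^b\pi(\xi^i)\le C\zeta(\xi^i_x)\zeta(\xi^i_y)\pi(\xi^i).$$
The configurations $\eta^0$ and $\xi^i$ satisfy (R1), and each comes from at most $n$ configurations $\eta$. It follows that
$$\mu(E_{x,y,n})\le Cn^{1-b}\mu\big(\eta_x\ge M,\ \text{(R1)}\big)+Cn^2|x-y|\sum_{\xi:\ \text{(R1)}}\pi(\xi)\zeta(\xi_x)\zeta(\xi_y)\Gamma(\xi).$$
We multiply by $L^3/(|x-y|n^2)$ and sum over $x,y,n$. The result is at most
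$$CL^3M^{-1-b}K\log L+CK^2\mathcal D\log L.$$
Since $M^{1+b}\ge L^3$, this proves (5.11). Hence the laws of $\eta(t_L)$ are well prepared.

*The initial layer.* Assume now that $\sigma^L(0)\to\sigma_0\ge0$. Define
$$\gamma_x:=\rho_c+\frac{N-\rho_cL}m\,\sigma_0\Big(\Big[\frac xL,\frac{x+1}L\Big)\Big).$$
Then $\gamma_x\ge\rho_c$ and $\sum\gamma_x=N$. Let $U$ have mean zero and satisfy $U_x-U_{x-1}=\eta_x-\gamma_x$. Set $Y:=L^{-3}\sum_xU_x^2$.

The function $Y$ is bounded. It tends to zero exactly when the empirical measures of $\eta$ and $\gamma$ have the same weak limit. So $EY(0)\to0$, and we must show that $EY(t_L)\to0$. We split the time interval at $t_L':=L^{-1+1/(4b)}$.

*Times before $t'_L$.* A jump across the edge $\{x,x+1\}$ changes $L^3Y$ by $\mp2U_x+1-1/L$, with the minus sign for a jump to the right. Hence
$$L^3\mathcal LY\le-2\sum_xg(\eta_x)(\eta_x-1-\gamma_x).$$
Divide the ring into $n=\lceil\sqrt L\rceil$ arcs as in (5.1). On an arc $B$ set
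$$X(\xi):=\sum_B(\xi_x-\gamma_x),\qquad a_x:=\xi_x-\gamma_x-X_+v_x^++X_-v_x^-,$$
where $X_\pm$ are the positive and negative parts of $X$. This field has zero sum.

The number $X:=X(\eta-e_x)=\sum_B(\eta_y-\gamma_y)-1$ does not depend on $x\in B$. If it is positive, then $\sum_B(\eta_y-\rho_c)>0$. By Lemma 5.2,
$$\sum_Bg(\eta_x)(\eta_x-1-\gamma_x)=\operatorname{div}a+X_+\operatorname{div}v^+-X_-\operatorname{div}v^-\ge\operatorname{div}a+X-\frac{C|X|}r.$$
Here $r\ge|B|^{1/b}$. Over all arcs, the numbers $X$ add up to $-n$, and their moduli add up to at most $CL$. We apply (5.1) with $\Phi_B=C\sum_B(\eta_x+\gamma_x+1)$, and obtain
$$\frac d{dt}EY\le CL^{1-1/(2b)}+CL^{-1/4}\mathcal D^{1/2}.$$
Since $\int_0^\infty\mathcal D\le CL$, we conclude that
$$EY(t_L')\le EY(0)+CL^{-1/(4b)}+CL^{-1/4+1/(8b)}\to0.$$

*Times after $t_L'$.* By reversibility,
$$\frac d{dt}EY=-L^3\sum_{\xi,x}\pi(\xi)\big[u^2(\xi+e_{x+1})-u^2(\xi+e_x)\big]\big[Y(\xi+e_{x+1})-Y(\xi+e_x)\big].$$
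The last factor is at most $L^{-3}(2|U_x|+1)$ in modulus, with $U$ computed at either configuration. By the Cauchy-Schwarz inequality and (2.1),
$$\frac d{dt}\big(EY+L^{-2}\big)^{1/2}\le C\mathcal D^{1/2}.$$
Proposition 4.1 gives
$$\int_t^{2t}\mathcal D^{1/2}\le(tH(t))^{1/2}\le C(\log L)^3\big[t^{1/4}+(Lt)^{(1-p)/2}\big].$$
The sum of these bounds over $t=2^jt_L'\le t_L$ tends to zero, because $p>1$. Hence $EY(t_L)\to0$. ∎

### 5.5 Counting births

We prove Proposition 4.3. If $h$ is a convex combination of indicators of arcs, then (R2) gives
$$\Big|\sum_xh(x)(\eta_x-\rho_c)-\sum_{x\text{ pile}}h(x)\eta_x\Big|\le KM. \tag{5.12}$$

*Fast growth requires a nearby pile.* Let $s<t$ and $y$ satisfy
$$\Theta\le\eta_y(s)\le2\Theta,\qquad\eta_y(t)-\eta_y(s)\ge\frac\Theta{2n_0}.$$
We claim that
$$t-s\ge L^{-3},\qquad W(\eta(s))\ge\frac1{4K^3(t-s)}. \tag{5.13}$$
Let $r:=\lceil K^3L^3(t-s)/\Theta^2\rceil$. Suppose that at time $s$ there is no pile $x\ne y$ with $|x-y|<r$. Let $h$ be the tent of radius $r$ at $y$, or $h\equiv1$ if $r>L/2$. We apply (5.12) at both times, together with (R4) or conservation of mass. This gives
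$$\frac\Theta{2n_0}\le2KM+M+\Theta K^{-1/2},$$
which is false for large $L$. So such a pile exists, and $1\le|x-y|<K^3L^3(t-s)/\Theta^2$. Both claims in (5.13) follow.

*The cost of a birth.* Consider a birth at $y$. Let $s_0$ be the last time during it at which $\eta_y$ leaves the level $\Theta$. For $1\le j\le n_0$, let $s_j$ be the first later time at which $\eta_y=\Theta(1+j/n_0)$.

By (5.13) we have $s_1-s_0\ge L^{-3}$, while $s_{n_0}-s_0\le L$. Since $K^{n_0-1}>L^4$, some $1\le j<n_0$ satisfies
$$s_{j+1}-s_0\le K(s_j-s_0).$$
We apply (5.13) with $t=s_{j+1}$ to every $s\in[s_0,s_j)$, and find
$$\int_{s_0}^{s_j}W(\eta(s))\,ds\ge\frac1{4K^4}.$$
Each time belongs to at most $K$ of these intervals, since there are at most $K$ piles. By (R5), there are at most $4K^4\cdot K\cdot K^3$ births. ∎

### 5.6 Convergence for well prepared data

#### Harmonic masses

Let $S=\{x_1,\dots,x_k\}\subset\mathbb T_L$ be cyclically ordered, with $L\ell_i$ edges from $x_i$ to $x_{i+1}$. Let $h_i$ equal $1$ at $x_i$, vanish at the other points of $S$, and be linear in between. Set
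$$X_i:=\frac1L\sum_xh_i(x)(\eta_x-\rho_c),\qquad\varphi_i:=L\,(g(\eta_{x_i})-1).$$
Then $\sum X_i=N/L-\rho_c$. If $k=1$, then $X_1$ is constant. If $k\ge2$, the discrete Laplacian of $h_i$ is supported in $S$, and
$$L^3\mathcal LX_i=\frac{\varphi_{i-1}-\varphi_i}{\ell_{i-1}}+\frac{\varphi_{i+1}-\varphi_i}{\ell_i}. \tag{5.14}$$

A jump in the $i$-th arc moves an amount $1/(L^2\ell_i)\le1/L$ between $X_i$ and $X_{i+1}$. These jumps have quadratic variation rate $2q_i/\ell_i$, where $q_i$ is the average of $(g(\eta_x)+g(\eta_{x+1}))/2$ over the edges of the arc.

If $\eta$ is regular and the sites of $S$ are occupied, then
$$q_i\le C,\qquad|q_i-1|\le\frac K{(L\ell_i)^{1/2}},\qquad\frac{q_i}{\ell_i}\ge\frac c{\ell_i+1/K}. \tag{5.15}$$
The second bound is (R3), and it implies the third when $L\ell_i\ge4K^2$. For shorter arcs, the endpoints alone give $q_i/\ell_i\ge c/(L\ell_i^2)\ge cK$.

#### Following the piles

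Let $T_*$ be the minimum of $L$ and the infimum of the times $t$ such that the path is not regular on $[0,t]$. For well prepared data, $T_*\to\infty$ in probability.

For $t<T_*$ we use a set $S(t)$ that varies with time. Initially it consists of the sites with $\eta_x\ge2\Theta$. A site enters when its occupation reaches $2\Theta$, and leaves when it falls to $\Theta$. By (R1) and (R2), the set is nonempty and has at most $K$ elements. By Proposition 4.3, it changes at most $K^9$ times.

Write $m_i:=\eta_{x_i}/L$, and set
$$\omega:=3K\Theta/L\le CK^{-97},\qquad Z_i:=X_i+2\omega.$$
By (5.12),
$$m_i+\omega\le Z_i\le m_i+3\omega.$$
We set $Z=0$ at sites outside $S(t)$. A change of $S(t)$ then changes $Z$ by at most $4\omega$ at each site.

By (1.1), $|\varphi_i-b/Z_i|\le C\omega/m_i^2$. For $k\ge2$, the definition of $W$ gives
$$\sum_i\frac{|\varphi_i-b/Z_i|+|\varphi_{i+1}-b/Z_{i+1}|}{\ell_i}\le CK\omega W. \tag{5.16}$$

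We apply Dynkin's formula between consecutive changes of $S(t)$. The particle jump that causes a change, or that occurs at $T_*$, is counted with the old set.

#### Proof of Proposition 4.4

For $t<T_*$, define $\Psi$ and $\mathcal Q$ by (2.3), with $Z_i$ in place of $m_i$ and $\ell_i+1/K$ in place of $\ell_i$. From $T_*$ on, set both equal to zero. The inequalities (5.5) apply with the same replacements.

For $|d|\le Z/2$ we have $\sqrt{Z+d}\le\sqrt Z+\frac12Z^{-1/2}d-cZ^{-3/2}d^2$. We use (5.14) to (5.16) and $Z_i\ge\omega$. The main first order term is nonpositive, as in the proof of Proposition 2.1. Hence the drift of $\Psi$ is at most
$$-c\mathcal Q+CK\omega^{1/2}W.$$
By (R5), the integral of the last term is at most $CK^4\omega^{1/2}$. The changes of $S(t)$ contribute at most $CK^{10}\omega^{1/2}$. Both quantities tend to zero, and setting $\Psi=0$ at $T_*$ only decreases it. Thus (5.6) holds, and Lemma 5.4 applies.

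In particular there is $s_L\in[t,2t]$ with $E\mathcal Q(s_L)\le Ct^{-7/6}$. At that time the variables $k$, $\max_iZ_i^{-1}$ and $\max_i(\ell_i+1/K)^{-1}$ are tight. The piles outside $S$ hold $o(L)$ particles in total, and the fluid satisfies (R2). This proves statement (1).

For statement (2), let $G:=\sum_iF(x_i/L)X_i$. Before $T_*$, it differs from $\langle F,\sigma^L\rangle$ by at most $C_FK\omega$. By (5.14), (5.16) and (5.5), its drift is bounded in modulus by
$$C_F\mathbf 1_{\{k\ge2\}}\sum_i|\varphi_i|\le C_F(\mathcal Q^{2/3}+K\omega W).$$
Its quadratic variation rate is at most $C_F\sum_iq_i\ell_i\le C_F$. The changes of $S(t)$ contribute at most $C_FK^{10}\omega$. Statement (2) follows from (5.7) and the boundedness of $\langle F,\sigma^L\rangle$. ∎

#### Proof of Proposition 4.5

*Reduction to deterministic data.* Let $p_{L,T}(\eta)$ be the probability that the path started from $\eta$ is not regular on $[0,T]$. If the laws of some random configurations are well prepared, then $p_{L,T}$ evaluated at them tends to zero in probability.

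By Skorokhod's representation, we may assume that this convergence is almost sure for all integer $T$, and that $(\sigma^L,\lambda^L)$ also converges almost surely. Almost every realization is then a well prepared deterministic sequence. So it suffices to treat deterministic data. By the strong Markov property, the same argument applies at tight stopping times, jointly with a convergent past.

We argue by induction on the number $k$ of atoms of $\sigma_0$. Mark the $k$ most occupied sites of $\eta(0)$. By the assumptions and (R2), their rescaled positions and masses converge to those of $\sigma_0$, after relabeling. Fix $T$ and a small $\kappa>0$. Let $\tau^\kappa$ be the first time at which a marked site has at most $\kappa L$ particles.

*No new condensates.* Before $\tau^\kappa\wedge T_*$, all marked sites belong to $S(t)$. Let $R\ge0$ be the sum of $Z$ over the unmarked sites of $S(t)$. Then $R(0)\to0$, because the marked masses add up to $m+o(1)$.

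In the drift of $R$, the arcs between two unmarked sites cancel. An arc of length $\ell$ between a marked site $x$ and an unmarked site $y$ contributes $(\varphi_x-\varphi_y)/\ell$. As long as $R<\kappa$, we have $Z_y<Z_x$. By (5.16), the drift of $R$ is then at most $CK\omega W$.

The integral of this bound and the effect of the changes of $S(t)$ are both $o(1)$. Hence, until it reaches $\kappa$, the process $R$ is dominated by a nonnegative martingale with initial value $o(1)$. By Doob's inequality, the supremum of $R$ before $\tau^\kappa\wedge T$ tends to zero in probability.

Thus the unmarked piles hold $o(L)$ particles in total, uniformly up to that time. If $k=1$, the marked mass stays at $m+o(1)$, and the proof is complete.

*Up to the first extinction.* Let $k\ge2$, and now take $X_i$ relative to the fixed set of marked sites. By (5.12) and the previous step, $X_i=m_i+o(1)$ uniformly before $\tau^\kappa\wedge T$, in probability.

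On this interval $\varphi_i=b/X_i+o(1)$, the lengths $\ell_i$ have positive limits, $q_i=1+o(1)$, and the jumps are $O(L^{-2})$. By (5.14), the drift and the covariation converge to those of (2.2). The coefficients of (2.2) are smooth while the masses are positive. The diffusion approximation theorem [8, Theorem 7.4.1], applied with localization, gives the following for all but countably many small $\kappa$: the time $\tau^\kappa$ and the masses stopped at it converge jointly in law to the corresponding objects for (2.2).

By Proposition 2.1, the solution of (2.2) is continuous up to its first extinction time, which is finite. Hence, if $\kappa_L\to0$ slowly enough, the process stopped at $\tau^{\kappa_L}$ converges, jointly with this time, to the condensate diffusion stopped at its first extinction.

*Restart.* At that time the limit has fewer than $k$ atoms, and the laws of $\eta(\tau^{\kappa_L})$ are well prepared. We apply the induction hypothesis as explained in the first step, and join the two pieces. ∎

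### 5.7 Proof of the main results

Proposition 2.1 is uniform in the starting point. Applying it from arbitrarily small times, we see that every coarsening process satisfies (5.7) and
$$E\int_t^\infty\mathcal Q\le C(1+t^{-1/6}),\qquad E\int_0^\infty\mathcal P\le C. \tag{5.17}$$

#### Proof of Theorem 3.1

*Limit dynamics and initial condition.* By Proposition 4.2, we can apply Proposition 4.4 to the process started at time $t_L$, with $t=2^{-j}$. Along a subsequence, the times $s_L$ converge, and Proposition 4.5 applies from time $t_L+s_L$. A diagonal argument in $j$ proves statement (1).

Under the assumption of statement (2), we have $\sigma^L(t_L)\to\sigma_0$. Proposition 4.4(2) then gives $E|\langle F,\sigma(t)-\sigma_0\rangle|\le C_Ft^{2/9}$ for every smooth $F$. This proves statement (2).

*Uniqueness.* Let $\sigma_0\in\mathcal A$ have atoms $z_j$, and let $\sigma$ be a limit point. Constants may now depend on $\sigma_0$. It is enough to prove that
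$$\lambda(\sigma(t))\to\lambda(\sigma_0)\quad\text{in probability as }t\to0^+. \tag{5.18}$$
Indeed, along the subsequence that defines $\sigma$, a diagonal argument then gives times $s_L\ge t_L$ with $s_L\to0$ and $(\sigma^L,\lambda^L)(s_L)\to(\sigma_0,\lambda(\sigma_0))$. Proposition 4.5 identifies $\sigma$ as the condensate diffusion started from $\sigma_0$.

Let $\varphi$ be the function on $\mathbb T$ that equals $b/m_i$ at $x_i$ and is linear in between. For Lipschitz $F$, the drift of $\langle F,\sigma(t)\rangle$ is $-\int F'\varphi'\,dx$, and its quadratic variation rate is bounded. By (5.5) and (5.7), this drift is integrable near $t=0$. Hence $\sigma(t)\to\sigma_0$ almost surely.

Let $F$ be the distance from the set $\{z_j\}$, and let $d(t):=\langle F,\sigma(t)\rangle$. Integrating by parts, the drift of $d$ is at most $2\sum_j\varphi(z_j)$.

Choose continuous functions $0\le f_j\le1$ with $f_j(z_j)=1$, supported where $z_j$ is the nearest atom of $\sigma_0$. Let $\tau>0$ be the first time at which $\langle f_j,\sigma(t)\rangle\le\sigma_0(\{z_j\})/2$ for some $j$. Given $w>0$, let $\theta$ be the minimum of $\tau$ and the first time at which $d=w$. Before $\theta$, each $z_j$ has mass at least $c$ within distance $r:=Cw$.

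We claim that, before $\theta$,
$$\varphi(z_j)\le C+C(w\mathcal Q)^{2/3},\qquad\Psi\le C+C(w\mathcal P)^{1/4}. \tag{5.19}$$
Both bounds are clear when there is one atom, so assume that there are at least two.

Let $x_i$ be the atom nearest to $z_j$, at distance $a\le r$. By symmetry, assume that $z_j$ lies in the $i$-th arc. Then $\varphi(z_j)\le b/m_i+ba/(\ell_im_{i+1})$. The second term is at most $b(a\mathcal Q)^{2/3}$. If $x_i$ is the only atom within distance $r$ of $z_j$, then $m_i\ge c$. Otherwise $x_i$ is an endpoint of an arc of length at most $2r$, so $1/m_i\le(2r\mathcal Q)^{2/3}$. This proves the first bound.

For the second, note that an interval of length $l$ contains at most $1+(l\mathcal P)^{1/2}$ atoms. The atoms with $2^{n-1}w<F\le2^nw$ have total mass at most $2^{1-n}$. By the Cauchy-Schwarz inequality, they contribute at most $C2^{-n/2}\big(1+(2^nw\mathcal P)^{1/4}\big)$ to $\Psi$. The same bound with $n=0$ holds for the atoms with $F\le w$. Summing over $n$ proves (5.19).

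The process $\mathcal P$ is nonincreasing, because arcs only merge. By (5.17),
$$E\mathcal P(s)\le C/s,\qquad s\mathcal P(s)\to0\ \text{ almost surely as }s\to0^+.$$
For $s\le w$, the Markov property, Proposition 2.1 and (5.19) give
$$E\int_{s\wedge\theta}^{(2s)\wedge\theta}\mathcal Q\le CE[\Psi(s);\,s<\theta]\le C(w/s)^{1/4}.$$
We use Hölder's inequality on dyadic time intervals. For $t\le w$ we obtain
$$Ed(t\wedge\theta)\le Ct+Cw^{2/3}\sum_{s=t/2,\,t/4,\dots}s^{1/3}(w/s)^{1/6}\le Cw^{5/6}t^{1/6}.$$
Therefore $P(d(t)\ge w)\le P(\tau\le t)+C(t/w)^{1/6}$. This shows that $d(t)/t$ is tight as $t\to0^+$.

Choose $r_t\to0$ with $r_t/t\to\infty$ so slowly that $r_t\mathcal P(t)\to0$ in probability. With probability tending to one, each $z_j$ has at most one atom within distance $r_t$. The remaining mass is at most $d(t)/r_t$, which tends to zero in probability. This proves (5.18). ∎

#### Proof of Theorem 3.2

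*Upper bounds.* The number $k(t)$ is nonincreasing. By (5.5) and (5.17),
$$t\,E\big[k(t)^{7/2};\,k(t)\ge2\big]\le CE\int_{t/2}^t\mathcal Q\le C(1+t^{-1/6}).$$
For $t\le1$ this gives $Ek(t)\le Ct^{-1/3}$. For a large fixed $t$, the same estimate gives $P(k(t)\ge2)\le1/2$ from every starting point in $\mathcal A$. The exponential bound follows from the Markov property.

*Lower bound.* We use an interpolation argument in the spirit of Kohn and Otto [16]. Let $V_t$ be a primitive of $\sigma(t)-m\,dx$ on $\mathbb T$, and set
$$d(t):=\min_{a\in\mathbb R}\|V_t-a\|_{L^1},\qquad D(t):=\sup_{s\le t}Ed(s)\le m.$$
By assumption, $Ed(s)\to0$ as $s\to0^+$. Since $V_t$ has slope $-m$ on each arc,
$$d(t)\ge\frac m4\sum_i\ell_i^2\ge\frac m{4k(t)}. \tag{5.20}$$

Let $i(x)$ be the index of the arc that currently contains $x$, and set $dJ=0$ when $k=1$. Then $x\mapsto-\int_s^tdJ_{i(x)}$ is a primitive of $\sigma(t)-\sigma(s)$.

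For $t\le1$, the expected squared $L^2$ norm of its martingale part is at most $2E\int_0^tk\le Ct^{2/3}$. By (5.5), (5.20) and (5.7), the expected $L^1$ norm of its drift part is at most
$$2b\,E\int_0^t\mathcal Q^{2/3}\Big(\sum_i\ell_i^2\Big)^{1/3}\le C\sum_{s=t/2,\,t/4,\dots}\big(sD(t)\big)^{1/3}\Big(E\int_s^{2s}\mathcal Q\Big)^{2/3}\le Ct^{2/9}D(t)^{1/3}.$$
Letting the initial time tend to zero, we obtain
$$D(t)\le Ct^{1/3}+Ct^{2/9}D(t)^{1/3}.$$
Hence $D(t)\le Ct^{1/3}$, and (5.20) gives $E[1/k(t)]\le Ct^{1/3}$. Jensen's inequality then gives $Ek(t)\ge ct^{-1/3}$. ∎
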